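\documentclass[reqno]{amsart}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{bm}
\usepackage{enumitem}
\allowdisplaybreaks

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\balph}{\bm{\alpha}}
\newcommand{\bgam}{\bm{\gamma}}
\newcommand{\btau}{\bm{\tau}}
\newcommand{\bth}{\bm{\theta}}
\newcommand{\bmm}{\bm{m}}
\newcommand{\bk}{\bm{k}}
\newcommand{\bb}{\bm{b}}
\newcommand{\bs}{\bm{s}}
\newcommand{\bt}{\bm{t}}
\newcommand{\bx}{\bm{x}}
\newcommand{\bz}{\bm{z}}
\newcommand{\bv}{\bm{v}}
\newcommand{\bw}{\bm{w}}
\newcommand{\be}{\bm{e}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\nint}[1]{\|#1\|_{\R/\Z}}
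\def\SL{\operatorname{SL}}
\def\diag{\operatorname{diag}}
\def\Tr{\operatorname{Tr}}

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Polynomial density for algebraic vectors]{Polynomial density of the diagonal orbits of algebraic vectors, Cassels' problem, and gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1,\alpha_1,\ldots,\alpha_d$ be a basis for a real number field, with $d\ge 2$. We prove that the orbit of the associated lattice under the diagonal semigroup is $T^{-\kappa}$-dense in $\SL(d+1,\R)/\SL(d+1,\Z)$ by time $T$. This makes theorems of Shapira and of Lindenstrauss and Shapira quantitative, with a rate which is best possible up to the value of $\kappa$. We deduce a rate in Cassels' problem for these explicit vectors: for an absolute constant $c>0$ and all real $\gamma_1,\ldots,\gamma_d$,
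\[
\liminf_{n\to\infty}\,n(\log\log n)^{c}\prod_{i=1}^d\nint{n\alpha_i-\gamma_i}=0 .
\]
We also deduce, in every degree and signature, that the largest number of gaps of $\bmm\cdot\balph\bmod 1$ over boxes with sides at most $N$ is at least a power of $\log N$, for all large $N$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec.Intro}

For $\balph\in\R^d$ and $\btau\in\N^d$, let $G(\balph,\btau)$ be the number of distinct lengths among the arcs into which $\R/\Z$ is cut by the points
\[
m_1\alpha_1+\cdots+m_d\alpha_d,\qquad m_i\in\Z,\quad 0\le m_i<\tau_i .
\]
When $d=1$ this number is at most $3$, by the three gap theorem. When $d\ge2$, Haynes and Marklof \cite{HM} showed that it is unbounded for almost every $\balph$, and they related its unboundedness for a given $\balph$ to Littlewood's conjecture.

Throughout this paper $d\ge 2$, and $1,\alpha_1,\ldots,\alpha_d$ is a $\Q$-basis for a number field $K\subset\R$. For such $\balph$ the number of gaps is bounded over cubes, by an observation of Boshernitzan and Dyson (see \cite{BHJRS}). Haynes \cite{H} recently proved that, for cubic $K$, it is unbounded over general boxes. For complex cubic fields he obtained a growth rate along a sequence of boxes. For totally real ones he obtained no rate, because his proof rests on a theorem of Shapira \cite{S} which asserts the density of a certain orbit without saying how quickly it fills the space.

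The same lack of a rate affects the question for which Shapira's theorem was proved. Cassels \cite{Ca} asked whether there is a vector satisfying
\begin{equation}\label{eqn.Cassels}
\liminf_{|n|\to\infty}|n|\prod_{i=1}^d\nint{n\alpha_i-\gamma_i}=0\qquad\text{for every }\bgam\in\R^d .
\end{equation}
Shapira showed that almost every vector does, and so does every totally real cubic pair. Lindenstrauss and Shapira \cite{LS} extended this to all the vectors considered here. Gorodnik and Vishe \cite{GV} showed that, for almost every pair, a power of the five-fold iterated logarithm of $|n|$ may be inserted in \eqref{eqn.Cassels}. We know of no published rate for an explicit vector.

Our main result gives a rate for the orbit itself. Let $X=\SL(d+1,\R)/\SL(d+1,\Z)$ be the space of unimodular lattices in $\R^{d+1}$. The two lattices attached to $\balph$ are
\[
x_{\balph}=\{(q,q\balph-\bm p):q\in\Z,\ \bm p\in\Z^d\},\qquad
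z_{\balph}=\{(m_0+\bmm\cdot\balph,\bmm):m_0\in\Z,\ \bmm\in\Z^d\},
\]
and a box $\btau$ corresponds to the matrix $\hat g_{\btau}=\diag(\tau_1\cdots\tau_d,\tau_1^{-1},\ldots,\tau_d^{-1})$. For $0<\epsilon<1$ put
\begin{align*}
\cB(\epsilon)&=\{g\in\SL(d+1,\R):\|g-I\|\le\epsilon\},\\
X(\epsilon)&=\{h\Z^{d+1}:h\in\SL(d+1,\R),\ \|h\|\le1/\epsilon\}.
\end{align*}
We call a subset of $X$ \textit{$\epsilon$-dense} if it meets $\cB(\epsilon)\cL$ for every $\cL\in X(\epsilon)$.

\begin{theorem}\label{thm.Dense}
There is $\kappa=\kappa(\balph)>0$ such that, for all sufficiently large $T$, each of the sets
\[
\{\hat g_{\btau}z_{\balph}\}\quad\text{and}\quad\{\hat g_{\btau}^{-1}x_{\balph}\},\qquad\text{with}\quad\btau\in\N^d,\quad T^\kappa\le\log\tau_i\le T\quad(1\le i\le d),
\]
is $T^{-\kappa}$-dense in $X$. For an unbounded set of $T$ the same holds with a constant $\kappa>0$ which depends only on $d$.
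\end{theorem}

No rate faster than a power of $T$ is possible. Indeed, these sets are covered by $O((T/\epsilon)^d)$ sets of the form $\cB(\epsilon)\cL$, while $X$ has dimension $d(d+2)$, and so $\kappa\le 1/(d+1)$. The boxes which our proof uses are close to cubes: the ratios of their sides are at most $(\log|\btau|)^2$.

The first application is to Cassels' problem, in both its simultaneous and its dual form.

\begin{theorem}\label{thm.Cassels}
There is an absolute constant $\kappa_0>0$ such that the following hold for all $N$ which are sufficiently large in terms of $\balph$.
\begin{enumerate}[topsep=2pt,itemsep=4pt]
\item[(i)] For every $\bgam\in\R^d$ there is an integer $n\in[\log N,N]$ with
\[
n\prod_{i=1}^d\nint{n\alpha_i-\gamma_i}\le(\log\log N)^{-\kappa_0}.
\]
\item[(ii)] For every $\gamma\in\R$ there are integers $m_1,\ldots,m_d\in[\log N,N]$ with
\[
m_1\cdots m_d\,\nint{\bmm\cdot\balph-\gamma}\le(\log\log N)^{-\kappa_0}.
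\]
\end{enumerate}
\end{theorem}

For example, if $c<\kappa_0$ then for all real $\gamma$ and $\delta$,
\[
\liminf_{n\to\infty}\,n(\log\log n)^{c}\,\nint{n\sqrt[3]{2}-\gamma}\nint{n\sqrt[3]{4}-\delta}=0 .
\]
Thus these explicit pairs satisfy a stronger estimate than the one proved for almost every pair in \cite{GV}. The second application is to gaps.

\begin{theorem}\label{thm.Gaps}
There is $\kappa=\kappa(\balph)>0$ such that, for all sufficiently large $N$,
\[
\max_{|\btau|\le N}G(\balph,\btau)\ \ge\ (\log N)^{\kappa}.
\]
For an unbounded set of $N$ the exponent may be taken to depend only on $d$.
\end{theorem}

The exponents in these theorems are small, and we have not tried to optimize them. The thresholds for $T$ and $N$ are not effective, since we use Schmidt's theorem on simultaneous approximation. Our method says nothing about algebraic vectors which do not come from a basis for a field, such as $(\sqrt2,\sqrt3)$.

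The qualitative results in \cite{S} and \cite{LS} rest, through the work of Lindenstrauss and Weiss \cite{LW}, on Ratner's theorems. Our proof of Theorem \ref{thm.Dense} does not. It begins with units all but one of whose conjugates are nearly equal, an idea which is due to Peck \cite{P} and which was put in geometric form by Dhanda, Flynn, and Haynes \cite{DFH}. The powers of such a unit trace out a curve in $X$. At the start of this curve a lattice vector lies in a coordinate plane, which is the coincidence behind Peck's refinement of the theorem of Cassels and Swinnerton-Dyer \cite{CSD}. The new step is to go a short distance along the curve and rescale, so that this vector almost lies on an axis. A small piece of the curve then becomes a long line in a closed horosphere, and it fills that horosphere by Kronecker's theorem. Margulis's thickening argument finishes the proof. The plan of first filling a closed orbit and then expanding it was used in a different setting by Chow and Yang \cite{CY}. For $d=2$, Yang's effective form of Ratner's theorem \cite{Y} concerns closely related curves, and it may offer another route to the cubic case.

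For Theorem \ref{thm.Cassels} we construct, by means of the large sieve, one lattice all of whose translates contain a point with a small product of coordinates, and we steer the orbit very close to it. Second moment arguments for dilations modulo one go back at least to Alon and Peres \cite{AP}. For Theorem \ref{thm.Gaps} we steer the orbit close to a lattice which contains a ladder of gaps, like those in \cite{HM} and \cite{H}.

Section \ref{sec.Lattices} records the facts about $X$ which we need. Sections \ref{sec.Units}--\ref{sec.Dense} contain the proof of Theorem \ref{thm.Dense}: the curve is produced in Section \ref{sec.Units}, it is shown to fill a horosphere in Section \ref{sec.Fill}, and the argument is completed in Section \ref{sec.Dense}. Section \ref{sec.Cover} constructs the lattice needed for Cassels' problem, and Sections \ref{sec.Cassels} and \ref{sec.Gaps} prove Theorems \ref{thm.Cassels} and \ref{thm.Gaps}.

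\noindent\textbf{Notation:} Vectors are columns, and $\R^{d+1}$ has coordinates $x_0,\ldots,x_d$ and standard basis $\be_0,\ldots,\be_d$. We write $|\cdot|$ for the sup norm, $\|\cdot\|$ for the corresponding operator norm, and $\nint{\cdot}$ for the distance to the nearest integer. The group of positive diagonal matrices of determinant one is $A$, and $\cL^*$ is the lattice dual to $\cL$. Constants implied by $O$, $\ll$ and $\asymp$ depend only on $d$ in Section \ref{sec.Lattices}, are absolute in Section \ref{sec.Cover}, and may depend on $\balph$ elsewhere.

\section{Mixing on the space of lattices}\label{sec.Lattices}

For $h\in\SL(d+1,\R)$ we have $\|h^{-1}\|\ll\|h\|^d$. It follows that, for small $\epsilon$, the duals of the lattices in an $\epsilon^{d+1}$-dense set form an $\epsilon$-dense set. Permuting the coordinates or changing their signs preserves $\epsilon$-density. By Minkowski's second theorem, a unimodular lattice with no non-zero vector shorter than $\lambda\le1$ has a basis matrix of norm $O(\lambda^{-d})$.

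Let $m_X$ be the invariant probability measure on $X$. Our only input from dynamics is exponential mixing.

\begin{theorem*}[{\cite[Section 3]{KM}}]
There are $\chi>0$ and a Sobolev norm $\mathcal S$, both depending only on $d$, such that for all $f,f'\in C_c^\infty(X)$ and $a\in A$,
\[
\Bigl|\int f(\cL)f'(a\cL)\,dm_X(\cL)-\int f\,dm_X\int f'\,dm_X\Bigr|\ll\|a\|^{-\chi}\mathcal S(f)\mathcal S(f').
\]
\end{theorem*}

\begin{lemma}\label{lem.Mix}
There is $C_1=C_1(d)\in\N$ such that the following hold for all small $\epsilon$ and all $\cL,\cL'\in X(\epsilon)$.
\begin{enumerate}[topsep=2pt,itemsep=4pt]
\item[(i)] If $a\in A$ and $\|a\|\ge\epsilon^{-C_1}$, then $a\cB(\epsilon)\cL$ meets $\cB(\epsilon)\cL'$.
\item[(ii)] If $a\in A$, $\|a\|\ge2$ and $M\in\N$, then the set of $\cM\in X$ for which none of $a\cM,\ldots,a^M\cM$ lies in $\cB(\epsilon)\cL$ has measure at most $\epsilon^{-C_1}/M$.
\end{enumerate}
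\end{lemma}

\begin{proof}
If $\cL=h\Z^{d+1}$ and $g\ne I$ fixes $\cL$, then $h^{-1}(g-I)h$ is a non-zero integer matrix. The injectivity radius at a point of $X(\epsilon)$ is therefore $\gg\epsilon^{d+1}$. So there are smooth $f,f'\ge0$ of integral one, supported in $\cB(\epsilon)\cL$ and $\cB(\epsilon)\cL'$, with Sobolev norms at most $\epsilon^{-O(1)}$. If $C_1$ is large enough then the first integral in the theorem is positive, which proves (i).

For (ii), the function $M^{-1}\sum_{m=1}^Mf(a^m\cM)$ has mean one, and by the theorem its variance is $O(\mathcal S(f)^2/M)$. It vanishes on the set in question, so Chebyshev's inequality applies.
\end{proof}

\section{Nearly balanced units}\label{sec.Units}

Let $\sigma_0,\ldots,\sigma_d$ be the embeddings of $K$ in $\C$, with $\sigma_0$ the identity. Put $\alpha_0=1$, let $\alpha_0^*,\ldots,\alpha_d^*$ be the dual basis for the trace form, and let $\Lambda^*$ be its $\Z$-span. For $\xi=q\alpha_0^*+p_1\alpha_1^*+\cdots+p_d\alpha_d^*\in\Lambda^*$ we have $q=\Tr(\xi)$ and $p_i=\Tr(\alpha_i\xi)$. Hence
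\[
L_i(\xi):=q\alpha_i-p_i=\sum_{k=1}^d\Sigma_{ik}\,\sigma_k(\xi),\qquad\text{where}\quad\Sigma_{ik}=\alpha_i-\sigma_k(\alpha_i)\quad(1\le i,k\le d).
\]
Row operations give $\det\Sigma=\pm\det(\sigma_k(\alpha_i))_{0\le i,k\le d}\ne0$. Since $\sum_{i=0}^d\alpha_i\alpha_i^*=1$, we also have
\begin{equation}\label{eqn.Xi}
\xi=q-\sum_{i=1}^d\alpha_i^*L_i(\xi).
\end{equation}
Therefore
\[
y_{\balph}=\{(\xi,L_1(\xi),\ldots,L_d(\xi)):\xi\in\Lambda^*\}
\]
is the unimodular lattice $Px_{\balph}$, where $P\bx=\bx-(\sum_{i\ge1}\alpha_i^*x_i)\be_0$. With $a_t=\diag(e^{-dt},e^t,\ldots,e^t)$, we have
\begin{equation}\label{eqn.Asymp}
a_tx_{\balph}=\bigl(a_tP^{-1}a_{-t}\bigr)a_ty_{\balph},\qquad a_tP^{-1}a_{-t}=I+O(e^{-t})\quad(t\ge0).
\end{equation}

Let $\cZ$ be the set of real matrices of norm one of the form $\Sigma\diag(w_1,\ldots,w_d)\Sigma^{-1}$, with $w_k\in\C$ and $\sum_kw_k=0$. For $Z\in\cZ$ and $r\in\R$ put
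\[
E_Z(r)=\begin{pmatrix}1&0\\0&\exp(rZ)\end{pmatrix}\in\SL(d+1,\R).
\]
These matrices commute with every $a_t$.

\begin{lemma}\label{lem.Off}
There is $c_0=c_0(\balph)>0$ such that every $Z\in\cZ$ has an off-diagonal entry of absolute value at least $c_0$.
\end{lemma}

\begin{proof}
Since $\cZ$ is compact, it suffices to show that no $Z\in\cZ$ is diagonal. Suppose that one is. Then $(Z_{ii}-w_k)\Sigma_{ik}=0$ for all $i$ and $k$. The $w_k$ are not all equal, so the eigenvalue $w_1$ has multiplicity $s$ with $0<s<d$.

Let $K'$ be the field generated by the $s$ numbers $\alpha_i$ for which $Z_{ii}=w_1$, so that $[K':\Q]\ge s+1$. Each of the $d-s$ embeddings $\sigma_k$ with $w_k\ne w_1$ is the identity on $K'$, and so is $\sigma_0$. Hence $[K:K']\ge d-s+1$, and
\[
d+1\ge(s+1)(d-s+1)=d+1+s(d-s),
\]
which is absurd.
\end{proof}

We will use the following standard consequence of the theorem of Baker and W\"ustholz.

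\begin{theorem*}[\cite{BW}]
Given non-zero algebraic numbers $\beta_1,\ldots,\beta_\ell$, there is $C$ such that, whenever $B\ge2$ and $b_1,\ldots,b_\ell$ are integers in $[-B,B]$, the number $|\beta_1^{b_1}\cdots\beta_\ell^{b_\ell}-1|$ is either zero or at least $B^{-C}$.
\end{theorem*}

\begin{lemma}\label{lem.Unit}
There is $C=C(\balph)$ such that, for every sufficiently large $N$, there are $Z\in\cZ$ and real numbers $t$ and $\omega$ with
\[
1\le t\le N^{2d+1},\qquad N^{-C}\le\omega\le N^{-1},
\]
and
\[
a_{mt}\,y_{\balph}=E_Z(m\omega)\,y_{\balph}\quad\text{for all }m\in\N .
\]
\end{lemma}

\begin{proof}
The positive $u\in K$ of norm one with $u\Lambda^*=\Lambda^*$ form a subgroup of finite index in the unit group of an order. It is free abelian, with a basis $u_1,\ldots,u_\ell$, where $\ell+1\le d+1$ is the number of archimedean places of $K$. For $u$ in this group put $\phi_k(u)=u^{1/d}\sigma_k(u)$, for $1\le k\le d$. Each $\phi_k$ is a homomorphism, and $\prod_k\phi_k(u)=1$. The vector $(\log|\phi_k(u)|)_k$ has sum zero and has equal entries at conjugate embeddings, so it lies in a fixed space of dimension $\ell-1$.

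Let $B=N^{2d}$, and consider the more than $B^\ell$ units $u_1^{b_1}\cdots u_\ell^{b_\ell}$ with $0\le b_j\le B$. For a small constant $c=c(\balph)>0$, the possible values of $(\log|\phi_k(u)|,\arg\phi_k(u))_k$ can be divided into $O((BN)^{\ell-1}N^d)$ cells of diameter $c/(2N)$. For large $N$ two of the units fall in the same cell. Their quotient, in the appropriate order, is a unit $u>1$ with exponents in $[-B,B]$ and with
\[
\phi_k(u)=e^{w_k},\qquad|w_k|\le c/N\qquad(1\le k\le d).
\]
As the $w_k$ are small, their sum is zero, and conjugate embeddings give conjugate values of $w_k$. Hence $W=\Sigma\diag(w_k)\Sigma^{-1}$ is real. Put $\omega=\|W\|$. Then $\omega\asymp\max_k|w_k|$, and $\omega\le1/N$ if $c$ is small enough.

The list $\sigma_0(u),\ldots,\sigma_d(u)$ takes each of its values equally often. Since $u$ is irrational and $d\ge2$, its last $d$ members cannot all agree. So $e^{w_k-w_l}=\sigma_k(u)/\sigma_l(u)\ne1$ for some $k,l\ge1$, and the theorem above gives $\omega\ge N^{-C}$. Put $Z=W/\omega$ and $t=(\log u)/d$, so that $t\ll B$. If $t<1$ then $u$ has bounded conjugates, so it lies in a fixed finite set and $\omega\gg1$. Hence $t\ge1$ for large $N$.

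Finally, multiplication by $u$ permutes $\Lambda^*$. It multiplies $\xi$ by $e^{dt}$ and the vector $(L_i(\xi))_i$ by $\Sigma\diag(\sigma_k(u))\Sigma^{-1}=e^{-t}\exp(W)$. Thus $a_{-t}E_Z(\omega)$ fixes $y_{\balph}$, and so do its powers.
\end{proof}

\section{Filling a closed horosphere}\label{sec.Fill}

In this section $Z\in\cZ$ satisfies $|Z_{12}|\ge c_0$, we write $E=E_Z$, and all estimates are uniform in $Z$. Let $V=\{\bx\in\R^{d+1}:x_1=0\}$, and for $\bs\in V$ define
\[
U(\bs)\bx=\bx+(\bs\cdot\bx)\be_1,
\]
so that $U(\bs+\bs')=U(\bs)U(\bs')$. For a large parameter $R$ put
\[
\rho=R^{-d},\qquad D_R=\diag(R^{1-d},R^{d},R^{1-d},R,\ldots,R)\in A .
\]

The element $\xi=-\alpha_2^*$ gives the primitive vector $\be_2-\alpha_2^*\be_0$ of $y_{\balph}$. Let $\bv$ be its image under $D_RE(\rho)$. Since $\exp(\rho Z)=I+\rho Z+O(\rho^2)$, we have
\begin{equation}\label{eqn.V}
v_1=Z_{12}+O(R^{-d})\qquad\text{and}\qquad v_k=O(R^{-1})\quad(k\ne1).
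\end{equation}
In particular $|v_1|\asymp1$. Define a shear $\Phi$ and a lattice $\cL_R$ by
\[
\Phi\bx=\bx-\frac{x_1}{v_1}(\bv-v_1\be_1),\qquad\cL_R=\Phi D_RE(\rho)y_{\balph}.
\]
Then $\det\Phi=1$ and $\Phi^{\pm1}=I+O(R^{-1})$, and $v_1\be_1=\Phi\bv$ is a primitive vector of $\cL_R$. The orthogonal projection $\Gamma_R$ of $\cL_R$ to $V$ is therefore a lattice in $V$.

We first show that, near $r=\rho$, the rescaled curve follows a straight line in the orbit $U(V)\cL_R$.

\begin{lemma}\label{lem.Line}
Let $|s|\le R^{1/4}$ and $r=\rho+sR^{1-2d}/Z_{12}$. Then
\[
D_RE(r)y_{\balph}=\bigl(I+O(R^{-1/2})\bigr)U(s\be_2)\cL_R .
\]
\end{lemma}

\begin{proof}
Put $\vartheta=r-\rho$, so that $\exp(\vartheta Z)=I+\vartheta Z+O(\vartheta^2)$. Conjugation by $D_R$ multiplies the $(1,2)$ entry of this matrix by $R^{2d-1}$, and each other entry by at most $R^d$. Hence $D_RE(\vartheta)D_R^{-1}=U(s\be_2)+\Delta$, where
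\[
\|\Delta\|\ll|s|R^{1-d}+s^2R^{1-2d}\ll R^{-3/4}.
\]
It follows that $D_RE(r)y_{\balph}=gU(s\be_2)\cL_R$, with
\[
g=I+U(s\be_2)(\Phi^{-1}-I)U(-s\be_2)+\Delta\Phi^{-1}U(-s\be_2).
\]
Both error terms are $O(R^{-1/2})$, because $\|U(\pm s\be_2)\|\ll R^{1/4}$.
\end{proof}

To see that this line is well distributed we use Schmidt's theorem.

\begin{theorem*}[\cite{Sch}]
If $1,\beta_1,\ldots,\beta_\ell$ are real algebraic numbers which are linearly independent over $\Q$, and if $\mu>0$, then $\inf_{q\in\N}q^{1+\mu}\prod_i\nint{q\beta_i}>0$.
\end{theorem*}

\begin{lemma}\label{lem.Dioph}
Let $0<\mu\le1/10$, let $R$ be large in terms of $\balph$ and $\mu$, and let $1\le H\le R^{1/(4d)}$. Then every non-zero $\bw\in\Gamma_R$ with $|\bw|\le H$ satisfies $|w_2|\ge H^{-d}R^{-\mu}$.
\end{lemma}

\begin{proof}
Lift $\bw$ to a vector of $\cL_R$ whose $\be_1$-coordinate is at most $|v_1|$ in absolute value, and let $\bx$ be the image of this lift under $\Phi^{-1}$. By \eqref{eqn.V},
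\[
|\bx|\ll H,\qquad x_1\ll1,\qquad x_2=w_2+O(R^{-1}).
\]
Also $\bx=D_RE(\rho)(\xi,\bm L)$ for some $\xi\in\Lambda^*$, with $\bm L=(L_i(\xi))_i$. Thus $\xi=R^{d-1}x_0$, and
\[
\bm L=\exp(-\rho Z)\bm Y,\qquad\bm Y=(R^{-d}x_1,R^{d-1}x_2,R^{-1}x_3,\ldots,R^{-1}x_d).
\]
Here $\rho|\bm Y|\ll H/R$, so $L_2\ll HR^{d-1}$ and $L_i\ll H/R$ for $i\ge3$. Expanding to first order in $\rho$ gives
\[
L_1=-Z_{12}\,x_2/R+O(R^{-d})\ll R^{-1}(|w_2|+R^{-1}).
\]
By \eqref{eqn.Xi}, the integer $q=\Tr(\xi)$ satisfies $q\ll HR^{d-1}$.

Suppose that $q=0$. Then the $L_i=-p_i$ with $i\ne2$ are integers of size $O(H/R)$, so they vanish. This gives $\xi\in\Z\alpha_2^*$ and $\bw=\bm0$, which is excluded. So $q\ne0$, and we may apply Schmidt's theorem to the $\alpha_i$ with $i\ne2$, obtaining
\[
1\ll_\mu|q|^{1+\mu/(2d)}\prod_{i\ne2}|L_i|\ll R^{\mu/2}H^{d-1}(|w_2|+R^{-1}).
\]
Since $R^{\mu/2}H^{d-1}\le R^{1/2}$, the term $R^{-1}$ is negligible. Hence $|w_2|\gg_\mu H^{1-d}R^{-\mu/2}$, and the lemma follows.
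\end{proof}

We need Kronecker's theorem in the following quantitative form, which is the transference inequality between inhomogeneous and homogeneous minima \cite[Chapter XI]{Ca}. Let $\Gamma$ be a lattice and $\mathcal C$ a symmetric convex body in $\R^d$. If $\mathcal C+\Gamma^*\ne\R^d$, then there is a non-zero $\bw\in\Gamma$ with $\sup_{\bs\in\mathcal C}|\bs\cdot\bw|\ll_d1$.

\begin{proposition}\label{prop.Fill}
Let $0<\mu\le1/10$, and let $R$ be large in terms of $\balph$ and $\mu$. Then $\cL_R\in X(R^{-(d+1)\mu})$, and for every $\bs\in V$ there is $r\in[\rho/2,2\rho]$ with
\[
D_RE(r)y_{\balph}=\bigl(I+O(R^{-1/(8d)})\bigr)U(\bs)\cL_R .
\]
\end{proposition}

\begin{proof}
A non-zero vector of $\cL_R$ is either a multiple of $v_1\be_1$ or has a non-zero projection in $\Gamma_R$. By Lemma \ref{lem.Dioph} with $H=1$, its length is at least $R^{-\mu}$. This proves the first assertion.

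Put $\delta=R^{-1/(8d)}$, and let
\[
\mathcal C=\{\bs\in V:|s_2|\le R^{1/4},\ |s_k|\le\delta\text{ for }k\ne2\}.
\]
If $\mathcal C+v_1\Gamma_R^*\ne V$, then there is a non-zero $\bw\in\Gamma_R$ with $|\bw|\ll1/\delta$ and $|w_2|\ll R^{-1/4}$. But Lemma \ref{lem.Dioph} gives $|w_2|\gg R^{-1/8-\mu}$, and $1/8+\mu<1/4$. Therefore $\mathcal C+v_1\Gamma_R^*=V$.

An element $U(\bs)$ with $\bs\in v_1\Gamma_R^*$ changes each vector of $\cL_R$ by an integer multiple of $v_1\be_1$, so it fixes $\cL_R$. Consequently, for any $\bs\in V$, we can write $U(\bs)\cL_R=U(\bs')U(s\be_2)\cL_R$ with $|\bs'|\le\delta$ and $|s|\le R^{1/4}$. Now apply Lemma \ref{lem.Line}, noting that $|r-\rho|\ll R^{5/4-2d}=o(\rho)$.
\end{proof}

\section{Proof of Theorem \ref{thm.Dense}}\label{sec.Dense}

Let $N$ be large, and take $Z$, $t$ and $\omega$ from Lemma \ref{lem.Unit}. The statement of the theorem is unaffected by renumbering the $\alpha_i$, so by Lemma \ref{lem.Off} we may assume that $|Z_{12}|\ge c_0$. With $C_1$ as in Lemma \ref{lem.Mix}, put
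\[
R=\omega^{-1/(2d+1)},\qquad\beta=\frac{1}{8d((d+1)C_1+1)},\qquad\epsilon=R^{-\beta},\qquad\lambda=\epsilon^{-C_1}.
\]
These choices give $\lambda^{d+1}R^{-1/(8d)}=\epsilon$. We will use Proposition \ref{prop.Fill} with $\mu=\beta/(d+1)$, so that $\cL_R\in X(\epsilon)$. Fix a target $\cL'\in X(\epsilon)$.

\noindent\emph{Expanding the horosphere:} Let $b=\diag(\lambda^{-1},\lambda^d,\lambda^{-1},\ldots,\lambda^{-1})$. By Lemma \ref{lem.Mix}(i) there is $g\in\cB(\epsilon)$ with $bg\cL_R\in\cB(\epsilon)\cL'$. Write $g=pU(\bs)$, where $s_k=g_{1k}/g_{11}$ for $k\ne1$. Then $p=I+O(\epsilon)$, and $p_{1k}=0$ for $k\ne1$. These are the only entries which conjugation by $b$ can enlarge, so $bpb^{-1}=I+O(\epsilon)$. Hence
\[
bU(\bs)\cL_R=(I+O(\epsilon))\cL'.
\]
Put $D=bD_R$. Conjugation by $b$ enlarges errors by a factor of at most $\lambda^{d+1}$, so Proposition \ref{prop.Fill} supplies $r\asymp R^{-d}$ with
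\begin{equation}\label{eqn.Hit}
DE(r)y_{\balph}=(I+O(\epsilon))\cL'.
\end{equation}

\noindent\emph{Returning to the orbit:} The ratios of the diagonal entries of $D$ are at most $\lambda^{d+1}R^{2d-1}\le R^{2d}$. Choose $m\in\N$ with $|m\omega-r|\le\omega$, so that $m\asymp R^{d+1}$. By \eqref{eqn.Asymp} and Lemma \ref{lem.Unit},
\[
Da_{mt}x_{\balph}=\bigl(I+O(R^{2d}e^{-mt})\bigr)DE(m\omega)y_{\balph}=\bigl(I+O(R^{-1})\bigr)DE(r)y_{\balph}.
\]
We have $Da_{mt}=\hat g_{\btau'}^{-1}$ for a real vector $\btau'$ with $\log\tau_i'=mt+O(\log R)$. Let $\tau_i=\lceil\tau_i'\rceil$. This rounding changes the matrix by a factor of $I+O(R^{-1})$, so \eqref{eqn.Hit} gives
\[
\hat g_{\btau}^{-1}x_{\balph}=(I+O(\epsilon))\cL',\qquad R\le\log\tau_i\le t/\omega .
\]
We note in passing that $\tau_i/\tau_j\ll R^{2d}$ and $\log|\btau|\gg R^{d+1}$, which justifies the remark about the shape of the boxes in Section \ref{sec.Intro}.

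\noindent\emph{Conclusion:} Put $\kappa_1=\beta/(4d+2)$, which depends only on $d$. We have shown that, for large $N$, the set
\[
\{\hat g_{\btau}^{-1}x_{\balph}:\btau\in\N^d,\ \omega^{-\kappa_1}\le\log\tau_i\le t/\omega\}
\]
is $\omega^{\kappa_1}$-dense. Given a large $T$, take $N=T^{1/(C+2d+1)}$, with $C$ as in Lemma \ref{lem.Unit}. Then $t/\omega\le T$ and $\omega\le1/N$, which proves the assertion about $x_{\balph}$ with $\kappa=\kappa_1/(C+2d+1)$. Alternatively, for each $N$ we may take $T=\omega^{-2d-2}\ge t/\omega$, and this gives $\kappa=\kappa_1/(2d+2)$ for an unbounded set of $T$.

Finally, $\hat g_{\btau}z_{\balph}$ is obtained from the dual of $\hat g_{\btau}^{-1}x_{\balph}$ by changing the signs of the last $d$ coordinates. After dividing $\kappa$ by $d+1$, the assertions about $z_{\balph}$ therefore follow from the remarks at the start of Section \ref{sec.Lattices}. This completes the proof of Theorem \ref{thm.Dense}.

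\section{A lattice with no bad translates}\label{sec.Cover}

This section takes place in $\R^3$, so $X$, $A$, $\cB$ and $C_1$ refer to $d=2$. The vector $\balph$ plays no part in it.

\begin{proposition}\label{prop.Cover}
There is an absolute constant $C_2$ such that, for every small $\eta>0$, there is a lattice $\cL_\eta\in X(1/C_2)$ with the following property. For every $\bw\in\R^3$ there is $a\in A$, with $\log\|a\|\le\eta^{-C_2}$, such that $a(\cL_\eta+\bw)$ meets $[1,12]\times[-4\eta,4\eta]\times[1,12]$.
\end{proposition}

We will apply a random shear $u(r)\bx=\bx+rx_0\be_1$ to a fixed lattice, and show that a given $\bw$ fails with a probability so small that we can sum over all $\bw$. Put
\[
Q=\lceil\eta^{-60}\rceil,\qquad\Omega=[2,11]\times[-3\eta,3\eta]\times[2,11],\qquad\Theta=\bigl(Q^{-1}\Z\cap[1,2)\bigr)^2 .
\]
For $\bth\in\Theta$ let $\Lambda_{\bth}\in X$ be the lattice with basis
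\[
\be_1,\qquad\bb^{(1)}=\theta_1\be_0,\qquad\bb^{(2)}=\theta_2\be_0+\theta_1^{-1}\be_2,
\]
and write $\bb^{(0)}=\bm0$. The next lemma deals with one scale.

\begin{lemma}\label{lem.Sieve}
Let $\eta$ be small. For each $\bth\in\Theta$, suppose that we are given $\cM_{\bth}\in\cB(Q^{-3})\Lambda_{\bth}$ and $\bw_{\bth}\in\R^3$, the latter with $\be_0$-coordinate in $[-1,1]$. Let $\mathcal R\subset[-Q,Q]$ be a $1$-separated set such that $u(s)\cM_{\bth}+\bw_{\bth}$ misses $\Omega$ for all $s\in\mathcal R$ and $\bth\in\Theta$. Then $\#\mathcal R\le\frac12Q^{2/5}$.
\end{lemma}

\begin{proof}
Fix $\bth$, and write $\cM_{\bth}=g\Lambda_{\bth}$ with $g\in\cB(Q^{-3})$, and $\bw=\bw_{\bth}$. This lattice has a basis matrix of norm at most $5$, so it contains a point $\bz$ with $\bz+\bw\in[3,8]^3$. In particular $|z_0|\le9$. For $i\in\{0,1,2\}$, $|s|\le Q$ and integers $p\ll Q$, the set $u(s)\cM_{\bth}+\bw$ contains the point
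\[
u(s)\bigl(\bz+g(\bb^{(i)}+p\be_1)\bigr)+\bw=\bz+\bw+\bb^{(i)}+\bigl(p+s(z_0+b^{(i)}_0)\bigr)\be_1+O(Q^{-1}).
\]
Its $\be_0$- and $\be_2$-coordinates lie in $[2,11]$. Putting $\varphi=z_1+w_1$, it follows that every $s\in\mathcal R$ satisfies
\begin{equation}\label{eqn.Avoid}
\nint{\nu s+\varphi}>2\eta\qquad\text{for }\nu\in\{z_0,\ z_0+\theta_1,\ z_0+\theta_2\}.
\end{equation}

The three integers $\lfloor Q\nu\rfloor$ arising in \eqref{eqn.Avoid} determine $\bth$, since their differences are $Q\theta_1$ and $Q\theta_2$. As $\bth$ runs through its $Q^2$ values, at least $Q^{2/3}$ different integers must therefore occur. So we can select a $Q^{-1}$-separated set $\mathcal F$ of at least $\frac12Q^{2/3}$ of the frequencies $\nu$, each with an associated phase $\varphi_\nu$.

Let $\mathcal A$ be the $(\eta/11)$-neighbourhood of $\mathcal R$, and let $|\mathcal A|$ be its measure. Since $|\nu|\le11$, we have $\nint{\nu s+\varphi_\nu}>\eta$ for all $s\in\mathcal A$ and $\nu\in\mathcal F$. The function $\psi(x)=\eta^{-1}\max\{0,1-\nint{x}/\eta\}$ has non-negative Fourier coefficients, with $\hat\psi(0)=1$ and $\sum_k\hat\psi(k)=1/\eta$. Put $\Psi(\zeta)=\int_{\mathcal A}e^{2\pi i\zeta s}\,ds$. Then for $\nu\in\mathcal F$,
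\[
0=\int_{\mathcal A}\psi(\nu s+\varphi_\nu)\,ds=|\mathcal A|+\sum_{k\ne0}\hat\psi(k)e^{2\pi ik\varphi_\nu}\Psi(k\nu).
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eqn.CS}
|\mathcal A|^2\le\eta^{-1}\sum_{k\ne0}\hat\psi(k)|\Psi(k\nu)|^2 .
\end{equation}
For each $k\ne0$ the points $k\nu$ are $Q^{-1}$-separated. Gallagher's form of the large sieve and Plancherel's theorem therefore give
\[
\sum_{\nu\in\mathcal F}|\Psi(k\nu)|^2\ll Q\int_\R|\Psi|^2+\int_\R|\Psi\Psi'|\ll Q|\mathcal A| .
\]
Summing \eqref{eqn.CS} over $\nu$, we find that $|\mathcal A|\ll\eta^{-2}Q^{1/3}$. Hence $\#\mathcal R\ll\eta^{-3}Q^{1/3}\le Q^{1/20+1/3}$, and this exponent is less than $2/5$.
\end{proof}

\noindent\emph{Proof of Proposition \ref{prop.Cover}:} Put
\[
a=\diag(e,e,e^{-2}),\qquad b=\diag(Q^{-1/2},Q^{1/2},1),\qquad M=Q^{3C_1+3},\qquad J=QM .
\]
Then $a$ commutes with $u(r)$, and $bu(r)b^{-1}=u(Qr)$. Below, $m$ ranges over the integers in $[1,M]$ and $j$ over the integers in $(M,M+J]$.

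\noindent\emph{Choosing a lattice:} Call $\cM\in X$ \textit{rich} if for every $\bth\in\Theta$ some $a^m\cM$ lies in $\cB(Q^{-3})\Lambda_{\bth}$. By Lemma \ref{lem.Mix}(ii), the lattices which are not rich have measure at most $Q^2\cdot Q^{3C_1}/M=1/Q$. Let $n(\cL,r)$ be the number of $j$ for which $b^ju(r)\cL$ is not rich. Since $m_X$ is invariant, the mean of $n(\cL,r)$ over $X\times[0,1)$ is at most $J/Q$.

Fix an absolute constant $C_0$ with $m_X(X(1/C_0))\ge1/2$. There is then $\cL\in X(1/C_0)$ with $\int_0^1n(\cL,r)\,dr\le2J/Q$. For this $\cL$ the set
\[
\mathcal G=\{r\in[0,1):n(\cL,r)\le J/100\}
\]
has measure at least $1/2$.

\noindent\emph{One translate:} Fix $\bw$ with $|\bw|\le C_0$, and say that $r$ \textit{fails} for $\bw$ if all of the sets $a^mb^j(u(r)\cL+\bw)$ miss $\Omega$. Given a set $\cJ$ of at least $0.99J$ values of $j$, let $\mathcal E_{\cJ}$ be the set of failing $r\in[0,1)$ such that $b^ju(r)\cL$ is rich for every $j\in\cJ$.

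Suppose that $j\in\cJ$, and that a $Q$-adic interval of length $Q^{1-j}$ contains a point $r_0\in\mathcal E_{\cJ}$. Every point of the interval is of the form $r=r_0+sQ^{-j}$ with $|s|\le Q$, and
\[
a^mb^j(u(r)\cL+\bw)=u(s)\,a^mb^ju(r_0)\cL+a^mb^j\bw .
\]
The $\be_0$-coordinate of $a^mb^j\bw$ is at most $C_0e^MQ^{-M/2}\le1$ in absolute value. Since $b^ju(r_0)\cL$ is rich, Lemma \ref{lem.Sieve} applies. Treating alternate subintervals separately, it shows that at most $Q^{2/5}$ of the $Q$ subintervals of length $Q^{-j}$ meet $\mathcal E_{\cJ}$.

Multiplying these proportions over $j\in\cJ$, we see that $\mathcal E_{\cJ}$ has measure at most $Q^{-\frac35\#\cJ}\le Q^{-0.59J}$. Each failing $r\in\mathcal G$ lies in some $\mathcal E_{\cJ}$, so these $r$ have total measure at most $2^JQ^{-0.59J}$.

\noindent\emph{All translates:} The matrices $a^mb^j$ expand $\be_1$ by a factor of at most $e^MQ^{(M+J)/2}$, and they do not expand $\be_0$ or $\be_2$. So there is a set $\mathcal W\subset[-C_0,C_0]^3$, with
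\[
\#\mathcal W\le O\bigl(\eta^{-3}e^MQ^{(M+J)/2}\bigr)\le Q^{0.51J},
\]
such that every $\bw\in[-C_0,C_0]^3$ has a neighbour $\bw'\in\mathcal W$ satisfying $|a^mb^j(\bw-\bw')|\le\eta$ for all $m$ and $j$. Since $2^JQ^{-0.08J}<1/2$, some $r\in\mathcal G$ fails for no element of $\mathcal W$.

Put $\cL_\eta=u(r)\cL$. This lattice has a basis matrix of norm at most $2C_0$, so every $\bw\in\R^3$ is congruent modulo $\cL_\eta$ to a point of $[-C_0,C_0]^3$. Hence one of the sets $a^mb^j(\cL_\eta+\bw)$ comes within $\eta$ of $\Omega$. Finally, $\log\|a^mb^j\|\le M+(M+J)\log Q$, which is at most a fixed power of $1/\eta$. This proves the proposition.

\section{Cassels' problem: Proof of Theorem \ref{thm.Cassels}}\label{sec.Cassels}

Let $\kappa$ be as in Theorem \ref{thm.Dense}, let $N$ be large, and define $T$ and $\eta$ by
\[
T=\frac{\log N}{2d},\qquad\eta^{-C_2}=\frac{\kappa}{6}\log T .
\]
Then $\eta\asymp(\log\log N)^{-1/C_2}$. Put $\cL=\cL_\eta\oplus\Z^{d-2}\in X$, and extend the matrices in Proposition \ref{prop.Cover} by the identity. We find that for every $\bw\in\R^{d+1}$ there are $a\in A$ and $\bx\in a(\cL+\bw)$ with
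\begin{equation}\label{eqn.Point}
|x_1|\le4\eta,\qquad1\le x_k\le12\quad(k\ne1),
\end{equation}
and with all diagonal entries of $a$ in $[T^{-\kappa/3},T^{\kappa/6}]$.

By Theorem \ref{thm.Dense} there are $g\in\cB(T^{-\kappa})$ and $\btau$, with $T^\kappa\le\log\tau_i\le T$, such that $\hat g_{\btau}^{-1}x_{\balph}=g\cL$. Given $\bgam\in\R^d$, take $\bw=-g^{-1}\hat g_{\btau}^{-1}(0,\bgam)$, and let $a$ and $\bx$ be as above. The point $\bx'=aga^{-1}\bx$ satisfies $\bx'=\bx+O(T^{-\kappa/2})$, and it lies in $ag(\cL+\bw)$. Hence
\[
\bx'=a\hat g_{\btau}^{-1}(n,\ n\balph-\bm p-\bgam)\qquad\text{for some }n\in\Z,\ \bm p\in\Z^d .
\]
Since $1/2\le x_0'\le13$, we have
\[
\log N\le\tfrac12T^{-\kappa}e^{T^\kappa}\le n\le13\,T^{\kappa}e^{dT}\le N
\]
for large $N$. The matrix $a\hat g_{\btau}^{-1}$ preserves the product of the coordinates, so \eqref{eqn.Point} gives
\[
n\prod_{i=1}^d\nint{n\alpha_i-\gamma_i}\le|x_0'\cdots x_d'|\ll\eta+T^{-\kappa/2}\ll(\log\log N)^{-1/C_2}.
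\]
All of these estimates are uniform in $\bgam$. This proves (i) with $\kappa_0=1/(2C_2)$.

For (ii), interchange the coordinates $x_0$ and $x_1$ in $\cL$, so that $x_0$ becomes the small coordinate in \eqref{eqn.Point}. Choose $\btau$ and $g$ with $\hat g_{\btau}z_{\balph}=g\cL$, and take $\bw=-g^{-1}\hat g_{\btau}(\gamma,\bm0)$. The same argument produces a point
\[
\bx'=a\hat g_{\btau}(m_0+\bmm\cdot\balph-\gamma,\ \bmm),
\]
with $x_0'\ll\eta$ and $1/2\le x_i'\le13$ for $i\ge1$. As before, each $m_i$ with $i\ge1$ lies in $[\log N,N]$, and the product of the coordinates is $O(\eta)$. This completes the proof of Theorem \ref{thm.Cassels}.

\section{A stable ladder: Proof of Theorem \ref{thm.Gaps}}\label{sec.Gaps}

Following \cite{HM}, for $\cL\in X$ and $\bt\in[0,1)^d$ call $\bx\in\cL$ \textit{admissible} if $0\le x_i+t_i<1$ for $1\le i\le d$. Let $F(\cL,\bt)$ be the least positive value of $x_0$ at an admissible point. If $\bk\in\Z^d$ and $0\le k_i<\tau_i$, then the gap which starts at $\bk\cdot\balph$ is the least positive number $m_0+\bmm\cdot\balph$ with $0\le k_i+m_i<\tau_i$ for $1\le i\le d$. It therefore has length
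\begin{equation}\label{eqn.Dict}
(\tau_1\cdots\tau_d)^{-1}F\bigl(\hat g_{\btau}z_{\balph},(k_1/\tau_1,\ldots,k_d/\tau_d)\bigr).
\end{equation}

Let $T=\log N$, let $\kappa$ be as in Theorem \ref{thm.Dense}, and put
\[
J=\lfloor T^{\kappa/3}\rfloor,\qquad\delta=\frac1{4J},\qquad c=3^{1-d}.
\]
Let $\cM$ be the unimodular lattice with basis
\[
\bv=c\be_0-\delta\be_1-\delta\be_2,\qquad\bv'=\be_1+\tfrac12\be_2,\qquad3\be_2,\ \ldots,\ 3\be_d .
\]
For $1\le j\le J$ put $\bt^{(j)}=((j-\frac12)\delta,\frac12\delta,\frac12,\ldots,\frac12)$.

Consider a point $\bx=k\bv+l\bv'+\sum_{i\ge2}3n_i\be_i$ of $\cM$ with $0\le k\le J$. The numbers $x_i+t_i^{(j)}$ are
\[
l+(j-k-\tfrac12)\delta,\qquad\tfrac l2+3n_2+(\tfrac12-k)\delta,\qquad\tfrac12+3n_i\quad(i\ge3),
\]
and each is at distance at least $\delta/2$ from $0$ and $1$. The first lies in $[0,1)$ exactly when $l=0$ and $k<j$, or when $l=1$ and $k\ge j$. In the former case the remaining conditions force $\bx=\bm0$, and in the latter case they say that all $n_i$ vanish. So the non-zero admissible points with $0\le k\le J$ are precisely the points $k\bv+\bv'$ with $j\le k\le J$.

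By Theorem \ref{thm.Dense} there are $g\in\cB(T^{-\kappa})$ and $\btau$, with $e^{T^\kappa}\le\tau_i\le N$, such that $\hat g_{\btau}z_{\balph}=g\cM$. The matrix $g$ moves vectors of length $O(J)$ by $O(JT^{-\kappa})=o(\delta)$. An admissible point $g\bx$ whose $\be_0$-coordinate lies in $(0,(J+\frac12)c]$ therefore has $0\le k\le J$. For such $k$, neither applying $g$ nor moving $\bt^{(j)}$ by at most $\delta/4$ changes which points are admissible. Hence, uniformly in $j$,
\[
F(\hat g_{\btau}z_{\balph},\bt)=jc+o(1)\qquad\text{whenever }|\bt-\bt^{(j)}|\le\delta/4 .
\]
Since $1/\tau_i=o(\delta)$, for each $j$ there is such a $\bt$ of the form $(k_i/\tau_i)_i$ with $0\le k_i<\tau_i$. By \eqref{eqn.Dict}, we conclude that $G(\balph,\btau)\ge J\ge(\log N)^{\kappa/4}$ for large $N$. The last assertion of Theorem \ref{thm.Gaps} follows in the same way from the last assertion of Theorem \ref{thm.Dense}. This completes the proof.

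\end{document}
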